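# Learning Bounded Treewidth Graphical Models from Nearly Linearly Many Samples

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the following *density estimation* problem: from samples of a distribution $P$ over $[k]^n$ that factorizes over an unknown graph of treewidth $w$, compute a distribution within KL divergence $\varepsilon$ of $P$. For $w=1$, the Chow–Liu algorithm is efficient and has nearly optimal dependence on $n$ and $\varepsilon$. For $w\ge2$, maximizing the likelihood is NP-hard, and earlier efficient algorithms make further assumptions on $P$. We show that $\tilde O(k^{O(w)}\cdot n/\varepsilon)$ samples and $n^{O(w)}$ time per sample suffice for every such $P$. The hypothesis is a Bayesian network of in-degree $O(w)$ or, alternatively, a marginal of a model of treewidth $O(w)$. We also show that returning a model of treewidth $w$ itself is NP-hard for every $w\ge3$ when $k$ is part of the input.

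## 1 Introduction

A probabilistic model of high-dimensional data is useful only if one can compute with it. For graphical models, the standard condition that makes this possible is *bounded treewidth*, under which marginals and conditional probabilities can be computed exactly by dynamic programming. In applications the graph is rarely given, and must be inferred along with the parameters.

This paper is about learning such a model when the graph is unknown. The learner receives i.i.d. samples from a distribution $P$ on $[k]^n$ of treewidth at most $w$. It must output a distribution $Q$, which can be evaluated and sampled efficiently, with $d_{\rm KL}(P\|Q)\le\varepsilon$. We seek polynomial running time for each fixed $w$, and as few samples as possible.

Trees are well understood. The algorithm of Chow and Liu [CL68] finds the most likely tree, and for a fixed alphabet it needs only $\tilde O(n/\varepsilon)$ samples [BGPTV23, DP21]. Already for $w=2$, finding the most likely model is NP-hard [Sre03]. Narasimhan and Bilmes [NB04] and Chechetka and Guestrin [CG07] get around this, but only for *strongly connected* models, in which the relevant dependencies are bounded away from zero. The bound of [CG07] is $\tilde O(n^4/\varepsilon^2)$ samples. Does the guarantee for trees, with no assumption on the parameters and nearly linear sample size, extend to every fixed treewidth?

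We show that it does.

**Theorem 1.1 (Informal Main Theorem).** *Every distribution on $[k]^n$ of treewidth at most $w$ can be learned to KL divergence $\varepsilon$ from $m=\tilde O(k^{O(w)}\cdot n/\varepsilon)$ samples, in time $n^{O(w)}\cdot\tilde O(m)$. The output can be taken to be either*

1. *a Bayesian network of in-degree $O(w)$ on the $n$ variables, or*
2. *the marginal of an explicit model of treewidth $O(w)$ on $O(wn)$ variables.*

The graph may have unbounded degree, and the dependencies may be arbitrarily weak or deterministic. The second form of output supports exact inference. By Pinsker's inequality, $\tilde O(k^{O(w)}n/\varepsilon^2)$ samples suffice for total variation distance $\varepsilon$.

For fixed $k$ and $w$ the sample size is optimal up to logarithmic factors, since product distributions already require $\Omega(n/\varepsilon)$ samples. Exponential dependence on $w$ is also necessary, since the distribution of $w+1$ of the variables can be arbitrary.

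We obtain three further results:

- Polytrees of bounded in-degree, and more general Bayesian networks, can be learned efficiently from $\tilde O(n/\varepsilon)$ samples without knowing the skeleton (Corollary 3.3).
- Gaussian models of treewidth $w$ can be learned from $\tilde O(\mathrm{poly}(w)\,n/\varepsilon)$ samples, whatever their condition number (Theorem B.1).
- For every $w\ge3$, no algorithm running in time $\mathrm{poly}(n,k,1/\varepsilon)$ can output a model of treewidth $w$ on the original variables, unless NP = RP (Theorem 4.1). This holds even though $P$ is promised to have treewidth $w$.

Two questions are not resolved here. Our exponent of $k$ is $10w+13$, while $w+1$ is achievable in exponential time. Also, the hardness result does not cover $w=2$ or a fixed alphabet.

### 1.1 Related Work

Near-optimal analyses of the Chow–Liu algorithm are due to Bhattacharyya, Gayen, Price, Tan and Vinodchandran [BGPTV23] and to Daskalakis and Pan [DP21]. For larger treewidth, Karger and Srebro [KS01] approximate the optimal likelihood gain within a constant factor, which does not give small divergence. Exponential-time algorithms learn all bounded in-degree Bayesian networks from nearly linearly many samples [CDKS20].

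The closest works are [NB04, CG07]. Both find approximate conditional independencies and assemble them by dynamic programming. Under their connectivity assumption they return a model of treewidth $w$, which ours does not. To our knowledge, no earlier polynomial-time learner achieves nearly linear sample size for all models of treewidth two.

Other efficient learners need different assumptions. Those for Markov random fields require bounded interactions or probabilities bounded away from zero [AKN06, KM17]. Those for polytrees [CYBC24] and for networks with a chordal skeleton [BGJSV24] are given the skeleton, or assume that it can be recovered.

Our approach comes from distribution testing. Building on [DP17], Bhattacharyya, Canonne and Yang [BCY22] test whether a binary Bayesian network of in-degree $d$ is a product distribution with $\tilde O(2^{d/2}n/\varepsilon^2)$ samples. For testing closeness of two networks on different unknown graphs, the efficient tester of [CPSY26] has an additive $n^2/\varepsilon^4$ term. For fixed treewidth, Theorem 1.1 followed by the distance estimator of [BGMV20] needs only $\tilde O(n/\varepsilon^2)$ samples.

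### 1.2 Our techniques

*Upper bound.* The idea we take from [BCY22] is that independence in a sparse model can be certified without finding the graph. One tests all small sets of variables on a single sample, and the global error is at most a sum of local errors. Measuring these errors in squared Hellinger distance, local accuracy $\eta$ costs about $1/\eta$ samples rather than $1/\eta^2$.

We apply this conditionally on every small set $S$. As in [CG07], the test outcomes partition the remaining variables into parts that are nearly independent given $S$. One would like to assemble these partitions into a tree decomposition. However, weak dependencies go undetected, so the partitions can be finer than the true ones and need not fit together.

Recursing on each part also runs into trouble. The marginal on a part need not have small treewidth, and treating it as if it did makes the errors compound.

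We therefore choose every separator among *all* $n$ variables, even when splitting a small piece. A good separator then always exists, by the exact structure of $P$. The key estimate (Lemma 3.6) is that splitting any set $U$ costs $O(w\eta|U|)$ in divergence, however $U$ is scattered over the unknown graph. This strengthens a lemma of [CG07], whose bound is proportional to $n$. As in treewidth approximation algorithms [Ree92], each separator halves both the piece and its conditioning set. The total cost is then $\tilde O(w^2n\eta)$, so $\eta\approx\varepsilon/n$ suffices.

It remains to handle separator variables that belong to another piece. Generating hidden copies of them gives the second form of output. For the first form, we generate such a variable inside its own piece, which enlarges that piece's conditioning set. We keep these sets small by always letting the piece just enlarged act next. This rule is inspired by the ordering lemma for two trees in [DP17].

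*Lower bound.* The hard instances of [BCY22] use a *pointer* to select among many simple distributions that share one graph. We use a pointer to impose many constraints on one graph, each saying that a given set of vertices is connected. Meeting all of them with a graph of treewidth three is NP-hard, by a theorem of Gottlob and Greco [GG07].

## 2 Preliminaries

Throughout, $n,k\ge2$ and $w\ge1$, and we set
$$b:=w+1,\qquad t:=10b+3.$$
The notation $\tilde O(\cdot)$ hides factors polylogarithmic in its argument. We write $P_A$ for the marginal of $P$ on $A\subseteq[n]$, and $P_{A|S}$ for the conditional distribution of $X_A$ given $X_S$.

**Graphical models.** A *tree decomposition of width $w$* is a tree whose nodes $a$ carry *bags* $B_a\subseteq[n]$ of size at most $w+1$, such that the nodes containing any given vertex form a nonempty subtree. Its *graph* $G$ joins two vertices whenever they share a bag. A graph has treewidth at most $w$ if it is a subgraph of such a $G$.

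A distribution $P$ *has treewidth at most $w$* if $P(x)=\prod_a\phi_a(x_{B_a})$ for such a decomposition and some nonnegative functions $\phi_a$. It then has the *Markov property*: if $S$ separates $A$ from $B$ in $G$, then $X_A$ and $X_B$ are independent given $X_S$ [Lau96, Proposition 3.8].

A *Bayesian network* of in-degree $d$ is a distribution $\prod_vQ(x_v\mid x_{\Pi_v})$, where the parent sets $\Pi_v$ have size at most $d$ and define an acyclic graph.

**Entropy and distances.** Let $H(A)$ be the entropy of $P_A$ in nats, and $H(A\mid S):=H(A\cup S)-H(S)$. For disjoint $A,B,S$, the conditional mutual information is
$$I(A;B\mid S):=H(A\mid S)+H(B\mid S)-H(A\cup B\mid S).$$
We write $I_p$ when the underlying distribution is $p$ instead of $P$. A conditional divergence $d_{\rm KL}(p_{A|S}\|r_{A|S})$ is averaged over $X_S\sim p_S$.

For any distribution $p$ on the coordinates $A\cup B\cup S$, and any $r$ of the form $r_S\,r_{A|S}\,r_{B|S}$, expanding the logarithm gives
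$$d_{\rm KL}(p\|r)=I_p(A;B\mid S)+d_{\rm KL}(p_S\|r_S)+d_{\rm KL}(p_{A|S}\|r_{A|S})+d_{\rm KL}(p_{B|S}\|r_{B|S}).\tag{1}$$
The Hellinger distance $d_{\rm H}(p,q)=\frac1{\sqrt2}\|\sqrt p-\sqrt q\|_2$ satisfies $d_{\rm H}^2\le d_{\rm TV}$ and
$$2d_{\rm H}^2(p,q)\le d_{\rm KL}(p\|q)\le\Big(4+2\ln\max_x\frac{p(x)}{q(x)}\Big)d_{\rm H}^2(p,q).\tag{2}$$
For the last inequality, see [YB98, Lemma 4].

**Tools from previous work.** We use the following three results.

**Lemma 2.1** ([CT06, Theorem 11.2.1]). *Let $\hat p$ be the empirical distribution of $m$ samples from a distribution $p$ on $N$ points. Then $\Pr[d_{\rm KL}(\hat p\|p)>\delta]\le(m+1)^Ne^{-m\delta}$.*

**Lemma 2.2** ([RS86]). *Let $G$ have treewidth at most $w$, and let $Z$ be a set of vertices. There is a set $S$ of at most $w+1$ vertices such that each component of $G-S$ contains at most $|Z|/2$ vertices of $Z$.*

A *support* of nonempty sets $E_1,\dots,E_J\subseteq[n]$ is a graph on $[n]$ in which every $E_j$ induces a connected subgraph. Supports are called item graphs in [GG07].

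**Theorem 2.3** ([GG07]). *It is NP-hard to decide whether a given family of sets has a support of treewidth at most $3$.*

## 3 Upper Bound for Learning

The two parts of Theorem 1.1 are made precise as follows.

**Theorem 3.1.** *Let $\varepsilon,\beta\in(0,1/2]$, and let $P$ be a distribution on $[k]^n$ of treewidth at most $w$. Algorithm 1 takes*
$$m=O\Big(w^4k^{10w+13}\cdot\frac n\varepsilon\cdot\log^3\frac{nk}{\varepsilon\beta}\Big)$$
*samples and runs in time $n^{O(w)}\tilde O(m)$. With probability at least $1-\beta$, it outputs a Bayesian network $Q$ of in-degree at most $10w+12$ with $d_{\rm KL}(P\|Q)\le\varepsilon$.*

**Theorem 3.2.** *With the same sample size, running time and error guarantee, one can output a model of treewidth at most $6w+5$ on at most $4(w+1)n$ variables, together with its tree decomposition. Here $Q$ is its marginal on $n$ designated variables.*

The proof of Theorem 3.2 is deferred to Appendix A. Both theorems apply to directed models.

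**Corollary 3.3.** *Consider Bayesian networks of in-degree $d$ whose unknown skeleton has treewidth at most $w'$. They can be learned as above with $w=(w'+1)(d+1)-1$. This includes polytrees ($w'=1$) and networks with a chordal skeleton ($w'\le d$).*

*Proof.* Take a tree decomposition of the skeleton, and add to each bag the parents of its vertices. A parent already shares a bag with its child, so the result is still a tree decomposition. Every factor of the network now lies in a bag. For the last claim, a clique of the skeleton has at most $d+1$ vertices, because its last vertex has all the others as parents. ∎

The algorithm sees the data only through small marginals. Let $\hat P$ be the empirical distribution, with conditionals taken to be uniform where they are undefined. Set
$$\delta:=\frac{k^t\ln(m+1)+t\ln(n+1)+\ln(1/\beta)}m,\qquad \eta:=6\delta\big(4+2\ln(m^3k^t)\big).$$
The *local test* accepts a triple $(A,B,S)$ of disjoint sets if $I_{\hat P}(A;B\mid S)\le\delta$. The *local estimates* are
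$$\tilde P(x_A\mid x_S):=\Big(1-\frac1m\Big)\hat P(x_A\mid x_S)+\frac1{m\,k^{|A|}}.$$
A guarantee of the following kind for the empirical conditional mutual information appears in [BGPTV23]. We give a short proof through Hellinger distance.

**Lemma 3.4.** *With probability at least $1-\beta$, the following hold for all disjoint $A,B,S$ with $|A\cup B\cup S|\le t$.*

- **(L1)** *If $I(A;B\mid S)=0$, the local test accepts.*
- **(L2)** *If the local test accepts, then $I(A;B\mid S)\le\eta$.*
- **(L3)** *$d_{\rm KL}(P_{A|S}\|\tilde P_{A|S})\le\eta$.*

*Proof.* There are at most $(n+1)^t$ sets $U$ of size at most $t$. By Lemma 2.1, with probability at least $1-\beta$ all of them satisfy $d_{\rm KL}(\hat P_U\|P_U)\le\delta$. Assume this, and let $U=A\cup B\cup S$.

*Completeness.* If $I(A;B\mid S)=0$, we may apply (1) with $p=\hat P_U$ and $r=P_U$. This gives $I_{\hat P}(A;B\mid S)\le\delta$, which is (L1).

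*Soundness.* Suppose the test accepts. Put $r=\hat P_S\hat P_{A|S}\hat P_{B|S}$ and $\tilde r=\tilde P_S\tilde P_{A|S}\tilde P_{B|S}$. By (1), $d_{\rm KL}(\hat P_U\|r)\le\delta$. Pointwise, $\tilde r\ge(1-3/m)r$ and $\tilde r\ge m^{-3}k^{-t}$. The first bound gives $d_{\rm H}^2(r,\tilde r)\le3/m\le\delta$. The triangle inequality through $\hat P_U$ and $r$ then yields
$$d_{\rm H}^2(P_U,\tilde r)\le3\big(\delta/2+\delta/2+\delta\big)=6\delta.$$
By (2), $d_{\rm KL}(P_U\|\tilde r)\le\eta$. So each term in the decomposition (1) of this divergence is at most $\eta$, which gives (L2). Taking $B=\emptyset$, for which the test always accepts, gives (L3). ∎

We next turn test outcomes into partitions, following [CG07]. Fix $S$ with $|S|\le2b$. Call a set $U\subseteq[n]\setminus S$ with $2\le|U|\le2b$ *tied* if the test rejects $(A,B,S)$ for every partition of $U$ into two nonempty sets $A,B$. Let $\mathcal P_S$ be the partition of $[n]\setminus S$ into the connected components of the hypergraph of tied sets.

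For $U\subseteq[n]$, the cost of splitting $U$ along this partition is
$$\Delta_S(U):=\sum_{D\in\mathcal P_S}H(U\cap D\mid S)-H(U\mid S)\ \ge0.$$
Directly from the definition, for all $C,W\subseteq[n]$,
$$\sum_{D\in\mathcal P_S}H\big(C\cap D\mid(W\cap D)\cup S\big)-H(C\mid W\cup S)=\Delta_S(C\cup W)-\Delta_S(W)\le\Delta_S(C\cup W).\tag{3}$$

Say that $S$ is *balanced for $(C,W)$* if $|S|\le2b$ and every $D\in\mathcal P_S$ satisfies $|C\cap D|\le|C|/2$ and $|W\cap D|\le|W|/2$. We do not require $S\subseteq C\cup W$.

The next two lemmas are proved in Section 5. Both assume that $P$ has treewidth at most $w$ and that (L1) and (L2) hold.

**Lemma 3.5 (Balanced separators).** *For all $C,W\subseteq[n]$, some set $S$ is balanced for $(C,W)$.*

**Lemma 3.6 (Localization).** *For every $S$ with $|S|\le2b$ and every $U\subseteq[n]$, we have $\Delta_S(U)\le4b\eta|U|$.*

The algorithm *places* the vertices one at a time, assigning each its parents. It maintains a collection of *regions* $(C,W)$, one of which is *active*. In a region, $C$ is a set of unplaced vertices, and $W$ is the set of placed vertices on which they are conditioned.

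> **Algorithm 1: Learning a model of treewidth $w$**
>
> **Input:** $m$ samples from $P$.
>
> 1. Compute $\mathcal P_S$ for every $S$ with $|S|\le2b$.
> 2. Create the region $([n],\emptyset)$ and make it active. Whenever a region is created, search for a set that is balanced for it, and abort if there is none. This set is the region's *separator*, and it never changes.
> 3. While there is a region, let $(C,W)$ be the active one and $S$ its separator.
>    - **Place.** If $S$ contains an unplaced vertex $v$, let $(C',W')$ be the region with $v\in C'$, possibly the active one. Set $\Pi_v\gets W'$, move $v$ from $C'$ to $W'$, and make that region active.
>    - **Split.** Otherwise, delete $(C,W)$. For each $D\in\mathcal P_S$ that meets $C$, create the region $\big(C\cap D,\,(W\cap D)\cup S\big)$. Make any remaining region active.
> 4. **Return** $Q(x)=\prod_v\tilde P(x_v\mid x_{\Pi_v})$.

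At all times the sets $C$ partition the unplaced vertices, and the sets $W$ contain only placed vertices. A split preserves this because it occurs only once all of $S$ is placed. In particular, the parent sets define an acyclic graph.

For a region $R$, let $c_R\ge1$ be the size of its set $C$ at creation.

**Lemma 3.7.** *At most $2n$ regions are created, and $\sum_Rc_R\le n(1+\log_2n)$. Every region has $|W|\le8b+2$ at creation, and every parent set has size at most $10b+2$.*

*Proof.* Fix a vertex $v$, and consider the successive regions whose set $C$ contains $v$ at creation. By balance, $c_R$ at least halves from each to the next. So there are at most $1+\log_2n$ of them, and their values $1/c_R$ sum to at most $2$. Summing these two bounds over $v$ proves the first sentence.

Next we show that a region's set $W$ gains at most $2b+1$ vertices during its lifetime. Each gain makes the region active. The following step then either deletes the region or places a vertex of its separator. The latter can happen at most $2b$ times, which proves the claim.

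Now argue by induction, starting from $W=\emptyset$. Suppose a region is created with $|W|\le8b+2$. Each part of its partition contains at most half of that initial set. Hence each region created from it has a conditioning set of size at most
$$(4b+1)+(2b+1)+2b=8b+2.$$
Finally, a parent set is the set $W$ of some region just before one of its gains. Its size is therefore at most $8b+2+2b$. ∎

*Proof of Theorem 3.1.* Assume (L1)–(L3). By Lemma 3.5 the algorithm does not abort. It makes at most $n$ placements and $2n$ splits, and it ends with every vertex placed. Lemma 3.7 bounds the in-degree by $10b+2=10w+12$.

*Accuracy.* Consider the potential
$$\Phi:=\sum_{v\text{ placed}}H(v\mid\Pi_v)+\sum_{\text{regions }(C,W)}H(C\mid W).$$
Initially $\Phi=H([n])$. A placement leaves $\Phi$ unchanged, by the chain rule
$$H(C'\mid W')=H(v\mid W')+H\big(C'\setminus\{v\}\mid W'\cup\{v\}\big).$$

When a region $R=(C,W)$ is split, $S$ is disjoint from $C$, and $H(C\mid W\cup S)\le H(C\mid W)$. So by (3), $\Phi$ increases by at most $\Delta_S(C\cup W)$. The set $C\cup W$ has not changed since $R$ was created. By Lemmas 3.6 and 3.7, the increase is at most $4b\eta(c_R+8b+2)$. Summing over regions,
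$$\sum_vH(v\mid\Pi_v)-H([n])\le4b\eta n\,(\log_2n+16b+5).$$
Since $|\Pi_v|+1\le t$, we can apply (L3) at every vertex. Therefore
$$\begin{aligned}d_{\rm KL}(P\|Q)&=\sum_vH(v\mid\Pi_v)-H([n])+\sum_vd_{\rm KL}(P_{v|\Pi_v}\|\tilde P_{v|\Pi_v})\\&\le4b\eta n\,(\log_2n+16b+6).\end{aligned}\tag{4}$$

*Sample size.* Let $\ell=\ln\frac{nk}{\varepsilon\beta}$ and $m=\lceil Kw^4k^t\ell^3n/\varepsilon\rceil$ for a constant $K\ge3$. Then $\ln m=O(w\ell\ln K)$, so $\eta=O(k^tw^2\ell^2\ln^2K/m)$. The bound (4) is $O(w^2\ell n\eta)=O(\varepsilon\ln^2K/K)$. This is at most $\varepsilon$ when $K$ is a large enough absolute constant.

*Running time.* Step 1 runs at most $(n+1)^{4b}2^{2b}$ tests, each in time $\tilde O(m)$. Each of the at most $2n$ searches for a separator examines at most $(n+1)^{2b}$ partitions. The output tables have at most $nk^t\le m$ entries. ∎

## 4 The Hardness of Proper Learning

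This section shows that an efficient learner cannot be required to stay in the original class. The hardness of maximum likelihood [Sre03] does not imply this, since it concerns arbitrary input distributions.

**Theorem 4.1.** *Fix $w\ge3$. Suppose an algorithm runs in time $\mathrm{poly}(n,k,1/\varepsilon)$ and has the following guarantee. Given samples from any $P$ on $[k]^n$ of treewidth at most $w$, with probability at least $2/3$ it outputs a width-$w$ tree decomposition on $[n]$ over which some $Q$ with $d_{\rm TV}(P,Q)\le\varepsilon$ factorizes. Then NP = RP.*

**Definition 4.2 (Mixture of shared bits).** Let $\mathcal E=(E_1,\dots,E_J)$ be nonempty subsets of $[n]$. The distribution $P_{\mathcal E}$ has alphabet $[J]\times\{0,1\}$ and is sampled as follows.

1. Draw a uniform pointer $j\in[J]$ and an independent uniform bit $z$.
2. Set $X_v=(j,z)$ for $v\in E_j$, and $X_v=(j,0)$ for $v\notin E_j$.

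The theorem follows from two lemmas.

**Lemma 4.3 (Realizability).** *If $\mathcal E$ has a support of treewidth at most $w$, then $P_{\mathcal E}$ has treewidth at most $w$.*

*Proof.* We may assume the support is connected, since joining its components by bridges keeps the treewidth at most $w$. The distribution $P_{\mathcal E}$ is uniform on $2J$ points. These are exactly the points satisfying three kinds of constraints:

- adjacent vertices have the same pointer;
- a vertex with pointer $j$ that lies outside $E_j$ has bit $0$;
- adjacent vertices of $E_j$ with pointer $j$ have the same bit.

Indeed, connectivity of the graph forces a common pointer $j$, and connectivity of $E_j$ forces a common bit on $E_j$. Each constraint involves one vertex or one edge, and so lies in a bag. ∎

**Lemma 4.4 (Distance).** *Suppose $Q$ factorizes over a tree decomposition whose graph $G$ is not a support of $\mathcal E$. Then $d_{\rm TV}(P_{\mathcal E},Q)\ge1/(4J)$.*

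*Proof.* Choose $j$ and vertices $u,v$ in different components of $G[E_j]$. They are separated by $S=[n]\setminus E_j$. For $y,z\in\{0,1\}$, let $F_{yz}$ be the event that $X_u=(j,y)$, $X_v=(j,z)$, and $X_s=(j,0)$ for all $s\in S$. The Markov property gives
$$Q(F_{00})\,Q(F_{11})=Q(F_{01})\,Q(F_{10}).$$
Under $P_{\mathcal E}$, the two events on the left have probability $1/(2J)$ each, and the two on the right have probability $0$. If the distance were below $1/(4J)$, the left side would exceed $1/(4J)^2$ and the right side would be smaller than that. ∎

*Proof of Theorem 4.1.* Theorem 2.3 extends to every $w\ge3$. To see this, add $w-3$ new vertices, and add to the family every pair containing a new vertex. Each new vertex must then be adjacent to all other vertices, which raises the treewidth by exactly one.

Given $\mathcal E$, repeat sets so that $J$ is a power of two. Then $P_{\mathcal E}$ can be sampled exactly. Run the learner on it with $k=2J$ and $\varepsilon=1/(5J)$, stopping it if it exceeds its time bound. Accept if the output is a width-$w$ tree decomposition whose graph is a support of $\mathcal E$.

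If no support of treewidth at most $w$ exists, we never accept. If one exists, Lemmas 4.3 and 4.4 show that we accept with probability at least $2/3$. ∎

## 5 Useful results on approximate separators

Here we prove Lemmas 3.5 and 3.6. Fix a width-$w$ tree decomposition over which $P$ factorizes, let $G$ be its graph, and assume (L1) and (L2).

### 5.1 Existence of balanced separators

*Proof of Lemma 3.5.* Let $|S|\le2b$, and suppose a set $U\subseteq[n]\setminus S$ of size at most $2b$ meets two components of $G-S$. Let $A$ be its intersection with one of them, and $B=U\setminus A$. By the Markov property and (L1), the test accepts $(A,B,S)$, so $U$ is not tied. Consequently, every part of $\mathcal P_S$ lies within one component of $G-S$.

Now apply Lemma 2.2 once with $Z=C$ and once with $Z=W$. The union of the two resulting sets is balanced for $(C,W)$. ∎

### 5.2 Localization for arbitrary subsets

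Fix any $S$ with $|S|\le2b$, and write $\Delta=\Delta_S$. We first record that $\Delta$ is monotone. Adding a vertex of $S$ to $U$ does not change $\Delta(U)$. Adding a new vertex $v$ from a part $D$ changes it by
$$H\big(v\mid(U\cap D)\cup S\big)-H(v\mid U\cup S)\ge0.$$

The bound for small sets is essentially from [CG07].

**Lemma 5.1.** *If $|U|\le2b$, then $\Delta(U)\le2b\eta$.*

*Proof.* We may assume that $U$ is nonempty and disjoint from $S$. We show $\Delta(U)\le(|U|-1)\eta$ by induction on $|U|$.

If $U$ lies in one part, then $\Delta(U)=0$. Otherwise $U$ is not tied, so the test accepts $(A,B,S)$ for some partition of $U$ into nonempty sets $A,B$. By (L2),
$$H(U\mid S)\ge H(A\mid S)+H(B\mid S)-\eta.$$
For each part $D$, we also have $H(U\cap D\mid S)\le H(A\cap D\mid S)+H(B\cap D\mid S)$. Hence
$$\Delta(U)\le\Delta(A)+\Delta(B)+\eta\le(|U|-1)\eta.\qquad∎$$

For a general set $U$, the marginal $P_U$ need not factorize at all. The proof enlarges $U$ to a union of at most $2|U|$ bags on which the marginal does factorize.

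*Proof of Lemma 3.6.* Assume $U\ne\emptyset$, and root the tree decomposition. For each $u\in U$, mark one node whose bag contains $u$. Then mark the lowest common ancestor of every pair of marked nodes. The marked set is now closed under lowest common ancestors, and has $r\le2|U|$ nodes.

List the marked nodes as $a_1,\dots,a_r$, with ancestors before descendants. Then $a_1$ is an ancestor of all the others. Let $F_i$ be the bag of $a_i$, and put $F_{<i}=F_1\cup\dots\cup F_{i-1}$. For $i>1$, let $a_i'$ be the nearest marked proper ancestor of $a_i$, and let $F_i'$ be its bag. Put $F_1'=\emptyset$. Note that $F_i'\subseteq F_{<i}$.

Fix $i>1$, and consider the subtree rooted at the child of $a_i'$ that lies on the path to $a_i$. We claim that it contains none of $a_1,\dots,a_{i-1}$. Let $a$ be a marked node in this subtree. The lowest common ancestor of $a$ and $a_i$ is marked and lies strictly below $a_i'$. By the choice of $a_i'$, it must be $a_i$ itself. So $a$ is $a_i$ or a descendant of $a_i$, which proves the claim.

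Thus every tree path from $a_i$ to an earlier marked node passes through $a_i'$. It follows that $F_i\setminus F_i'$ is disjoint from $F_{<i}$, and that $F_i'$ separates it from $F_{<i}\setminus F_i'$ in $G$. Separation persists when $S$ is also removed. By the Markov property,
$$H(F_i\mid F_{<i}\cup S)=H(F_i\mid F_i'\cup S).$$

Let $U^*=F_1\cup\dots\cup F_r$, which contains $U$. The chain rule gives
$$H(U^*\mid S)=\sum_{i=1}^rH(F_i\mid F_i'\cup S).$$
For each part $D$, the chain rule and the fact that conditioning reduces entropy give
$$H(U^*\cap D\mid S)\le\sum_{i=1}^rH\big(F_i\cap D\mid(F_i'\cap D)\cup S\big).$$
Sum the last inequality over $D$, subtract the preceding equality, and apply (3) with $C=F_i$ and $W=F_i'$. Since $|F_i\cup F_i'|\le2b$, monotonicity and Lemma 5.1 yield
$$\Delta(U)\le\Delta(U^*)\le\sum_{i=1}^r\Delta(F_i\cup F_i')\le2|U|\cdot2b\eta.\qquad∎$$

## A Deferred Proofs

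*Proof of Theorem 3.2.* Assume (L1)–(L3). Let $C\neq\emptyset$ and $W$ be disjoint, with $|W|\le4b$. We define a procedure that takes values $y_W$ and generates values $x_C$. It uses a set $S$ that is balanced for $(C,W)$, chosen independently of $y_W$.

1. Draw $y_{S\setminus W}$ from $\tilde P(\cdot\mid y_W)$.
2. Set $x_v=y_v$ for $v\in S\cap C$.
3. For each $D\in\mathcal P_S$ that meets $C$, put $W_D=(W\cap D)\cup S$. Generate $x_{C\cap D}$ by an independent recursive call on $(C\cap D,W_D)$ with input $y_{W_D}$.

Balance gives $|W_D|\le4b$ and $|C\cap D|\le|C|/2$, so the recursion is well defined. Let $Q$ be the output distribution of the call on $([n],\emptyset)$. As in Lemma 3.7, there are at most $2n$ calls, and their sizes $|C|$ sum to at most $n(1+\log_2n)$.

*Structure.* Regard each coordinate drawn in Step 1 of each call as a separate variable. There are at most $4bn$ of these, and each $x_v$ is exactly one of them. Give each call the bag consisting of the variables it receives or draws. This bag has size at most $6b$ and contains the scope of the call's factor. Variables are passed only from a call to its children, so the recursion tree is a tree decomposition of width at most $6b-1=6w+5$.

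*Accuracy.* Let $e(C,W)$ be the conditional KL divergence from $P_{C|W}$ to the output law of the procedure. By data processing, it is at most the corresponding divergence for the pair $(X_{S\setminus W},X_{C\setminus S})$. By the chain rule, the latter equals
$$d_{\rm KL}\big(P_{S\setminus W|W}\,\big\|\,\tilde P_{S\setminus W|W}\big)+\Big[\sum_DH(C\cap D\mid W_D)-H(C\mid W\cup S)\Big]+\sum_De(C\cap D,W_D).$$
The first term is at most $\eta$, by (L3). The bracket is at most $4b\eta(|C|+4b)$, by (3) and Lemma 3.6. Summing over all calls,
$$d_{\rm KL}(P\|Q)\le2n\eta+4b\eta n\,(1+\log_2n+8b).$$
This is at most the bound in (4). The sample size and running time are therefore as in Theorem 3.1. ∎

## B Gaussian Graphical Models

The alphabet enters the accuracy analysis only through Lemma 3.4. Replacing that lemma gives a result for Gaussians.

**Theorem B.1.** *Let $P=N(0,\Sigma)$, where $\Sigma\succ0$ and the graph of nonzero entries of $\Sigma^{-1}$ has treewidth at most $w$. Let $\varepsilon,\beta\in(0,1/2]$. From*
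$$m=O\Big(w^3(w+\log n)\cdot\frac n\varepsilon\cdot\log\frac n\beta\Big)$$
*samples, using $n^{O(w)}m$ arithmetic operations, one can compute a Gaussian Bayesian network $Q$ of in-degree at most $10w+12$ such that $d_{\rm KL}(P\|Q)\le\varepsilon$ with probability at least $1-\beta$.*

*Proof.* Let $H$ denote differential entropy, still with $H(A\mid S)=H(A\cup S)-H(S)$. The derivation of (4) from (L1)–(L3) uses only the chain rule, nonnegativity of conditional mutual information, and the Markov property. It therefore remains valid, and it suffices to supply (L1)–(L3).

For centered Gaussians $p,q$, let $e^{s_1},e^{s_2},\dots$ be the eigenvalues of $\Sigma_q^{-1}\Sigma_p$. Then $\rho(p,q):=(\sum_is_i^2)^{1/2}$ is a metric [Bha07, Chapter 6], and
$$d_{\rm KL}(p\|q)=\frac12\sum_i(e^{s_i}-1-s_i).$$
The quantity $e^s-1-s$ lies between $s^2/3$ and $s^2$ for $|s|\le1$, and exceeds $1/3$ for $|s|>1$. Hence
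$$\rho^2/6\le d_{\rm KL}\le\rho^2/2\qquad\text{whenever }\rho\le1\text{ or }d_{\rm KL}\le1/6.\tag{5}$$

For $|U|\le t$, let $\hat P_U=N(0,\hat\Sigma_U)$, where $\hat\Sigma$ is the empirical second-moment matrix. If $m\ge t+u$, then with probability at least $1-2e^{-u}$,
$$\big\|\Sigma_U^{-1/2}\hat\Sigma_U\Sigma_U^{-1/2}-I\big\|_{\rm op}=O\big(\sqrt{(t+u)/m}\big)$$
[Ver18, Theorem 4.6.1]. Take $u=t\ln(n+1)+\ln(2/\beta)$. Then with probability at least $1-\beta$, all such $U$ satisfy $\rho^2(\hat P_U,P_U)\le\delta$, for some $\delta=O(w^2\log(n/\beta)/m)$. Our choice of $m$ ensures $\delta\le1/20$.

Run the local test with this threshold $\delta$, and use the conditionals of $\hat P$ as the local estimates. Property (L1) follows from (1) and (5), as in Lemma 3.4.

Suppose the test accepts $(A,B,S)$. Put $U=A\cup B\cup S$ and $r=\hat P_S\hat P_{A|S}\hat P_{B|S}$, which is a centered Gaussian. By (1) and (5), $\rho^2(\hat P_U,r)\le6\delta$. Hence $\rho^2(P_U,r)\le(1+\sqrt6)^2\delta\le12\delta$, and $d_{\rm KL}(P_U\|r)\le6\delta$. As in Lemma 3.4, identity (1) gives (L2) and (L3) with $\eta=6\delta$. Substituting into (4) completes the proof. ∎
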